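\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.85cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\HH}{\mathcal H}
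\newcommand{\MM}{\mathcal M}
\newcommand{\db}{\bar\partial}
\newcommand{\pa}[2]{\langle #1,#2\rangle}

\title[Linear equivalence of special cycles]{Linear equivalence and modularity of special cycles in arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove analogues of the Gross--Kohnen--Zagier and Manin--Drinfeld theorems for odd-dimensional arithmetic hyperbolic manifolds of simplest type over a field $F\neq\Q$. Below the middle codimension, and up to bounded torsion, special cycles are the coefficients of a holomorphic Siegel modular form modulo linear equivalence, and not only modulo homology. As a consequence, on a congruence manifold a harmonic form with rational periods has rational integral over every chain bounded by totally geodesic submanifolds of small codimension. We also answer a question of Christensen on special differential characters.
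\end{abstract}
\maketitle

\section{Introduction}

Kudla and Millson \cite{KM} showed that the homology classes of special cycles are coefficients of Siegel modular forms. On Shimura varieties one expects modularity to persist modulo rational equivalence. This is the theorem of Gross, Kohnen and Zagier \cite{GKZ} for modular curves, and of Borcherds \cite{Bo} for divisors; see \cite{YZZ,BR} for higher codimension. A real hyperbolic manifold has no Chow groups, but it has differential characters \cite{CS}, and Christensen \cite{Ch} has attached such characters to its special cycles. He showed that their generating series is modular modulo $\Z$ when paired with a null-homologous cycle, and he asked what happens for other cycles. We answer this question, and we prove that the Gross--Kohnen--Zagier theorem has a counterpart in real hyperbolic geometry.

Linear equivalence and Abel--Jacobi maps on Riemannian manifolds are developed in \cite{Hi,HLZ,DK}. For totally geodesic cycles in hyperbolic manifolds of higher dimension, the closest result we know is due to Emery \cite{Em}: an embedded separating hypersurface cuts off a rational fraction of the volume. Theorem \ref{thm:B} extends this to higher codimension.

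\subsection*{Results}

Let $F\neq\Q$ be a totally real field, let $n\geq3$ be odd, and put $k=\frac{n+1}2$. Let $(V,Q)$ be a quadratic space over $F$ with signatures
\[
(n,1),(n+1,0),\ldots,(n+1,0).
\]
A torsion-free arithmetic group $\Gamma$ gives a closed hyperbolic $n$-manifold $M$. (For $n\geq5$ the assumption $F\ne\Q$ is equivalent to compactness.) Fix $1\leq m\leq n$ and a $\Gamma$-invariant, $\Z$-valued Schwartz function $\Phi$ on $V(\Af)^m$. For $T\in\Sym_m(F)$ we then have a special cycle $c(T,\Phi)$ of codimension $m$.

The role of the Picard group is played by the group $\Pic^m(M)$ of differential characters whose curvature is a harmonic $m$-form. It is an extension
\[
0\to H^{m-1}(M,\R)/H^{m-1}(M,\Z)\to\Pic^m(M)\to H^m(M,\Z)\to0 .
\]
A cycle $Z$ of codimension $m$ has a class $\cl(Z)\in\Pic^m(M)$, and two cycles are linearly equivalent if their classes agree. If $Z=\partial s$, then $\cl(Z)$ records the integrals of harmonic forms over $s$. For points on a Riemann surface one recovers the usual notions.

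\begin{theorem}\label{thm:A}
Suppose that $2m<n$. There are an integer $N\geq1$, holomorphic Hilbert--Siegel modular forms $f_1,\ldots,f_e$ of genus $m$ and weight $k$ with integer Fourier coefficients, and classes $x_1,\ldots,x_e\in\Pic^m(M)$, such that
\[
N\sum_T\cl(c(T,\Phi))\,q^T=\sum_{i=1}^e f_i\otimes x_i .
\]
In particular, the classes $\cl(c(T,\Phi))$ generate a finitely generated group.
\end{theorem}

The next theorem makes no reference to modular forms. It says that in small codimension a null-homologous totally geodesic cycle is torsion in $\Pic^m(M)$, just as a cuspidal divisor of degree zero is torsion on a modular curve \cite{Ma,Dr}.

\begin{theorem}\label{thm:B}
Suppose that $\Gamma$ is a congruence subgroup and that $3m\leq n+1$. Let $s$ be a rational chain in $M$ whose boundary is a linear combination of closed oriented immersed totally geodesic submanifolds of codimension $m$. Then $\int_s\eta\in\Q$ for every harmonic form $\eta$ with rational periods.
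\end{theorem}

The characters $\hat c(T,\Phi,v)$ of \cite{Ch} are not harmonic. They depend on a positive definite matrix $v$, and their curvatures are the coefficients of the Kudla--Millson theta series. Let $\hat c$ be a differential character of complementary degree, with class dual to an $(m-1)$-cycle $c$. Using the $\R/\Z$-valued pairing $\star$, form the series
\begin{equation}\label{eq:S}
\sum_{T\in\Sym_m(F)}[\hat c(T,\Phi,v)\star\hat c]\,q^T .
\end{equation}
We call such a series \emph{modular modulo $\Z$} if it is the reduction of the Fourier expansion, with real coefficients, of a smooth function which has weight $k$ under a congruence subgroup. In Section \ref{sec:forms} we attach to the real homology class of $c$ a harmonic $(0,1)$-form $\Lambda(c,\Phi)$ on a Hilbert--Siegel modular variety. It settles the question raised at the end of \cite{Ch}.

\begin{theorem}\label{thm:C}
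A positive integer multiple of \eqref{eq:S} is modular modulo $\Z$ if and only if $\Lambda(c,\Phi)=0$. Moreover:
\begin{enumerate}[label=(\alph*),font=\upshape]
\item if $2m<n$, this holds for all $c$ and $\Phi$;
\item if $2m>n$, there is a $\Phi$ such that, for every $\Gamma$ fixing $\Phi$, it fails for some special cycle $c$.
\end{enumerate}
\end{theorem}

Here is the idea of the proof. The value of $\cl(c(T,\Phi))$ on $c$ is a Gauss linking integral. Let $B$ be the generating series of these real numbers. We must show that $B$ has rational coefficients up to a holomorphic modular form. If $c$ is a boundary, this comes from the rationality of linking numbers. In general we map $M$ in several ways into a hyperbolic manifold of dimension $n+4m$, and we take a signed sum of the images of $c$. The signs are chosen so that the theta series of the normal directions cancel in genus $m-1$, but add up to a non-zero form $f$ in genus $m$. By the theorem of Bergeron, Millson and Moeglin \cite{BMM}, the first property makes the signed sum a boundary. Its linking numbers with special cycles are rational, and if $\Lambda(c,\Phi)=0$ their generating series is $fB$ up to a holomorphic modular form. We then divide by $f$. Enlarging the quadratic space and dividing by theta series is a device of Borcherds, also used in \cite{YZZ}. What is new is its use to make the test cycle bound.

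Through \cite{BMM} and Lemma \ref{lem:arthur}, our positive results rely on Arthur's classification \cite{Ar}. For the results assumed in that book, see \cite{AGIKMS} and the recent preprint \cite{HD}. Theorem \ref{thm:C}(b) is independent of it.

\subsection*{Outlook}

We expect Theorem \ref{thm:B} to hold whenever $2m<n$. The stronger hypothesis is used only to separate two sets of Hecke eigenvalues. Our method gives no bound for $N$, and we do not know for which $m>n/2$ the conclusion of Theorem \ref{thm:A} fails.

\subsection*{Notation}

The real places of $F$ are $\infty_1,\ldots,\infty_r$, and $F\subset\R$ by means of $\infty_1$. The group $\Sp_m$ has rank $m$, and $\mathfrak H_m$ is its Siegel space. For $\tau\in\mathfrak H_m^r$ we put $v=\operatorname{Im}\tau^{(1)}$ and $q^T=\exp(2\pi i\sum_j\tr\tau^{(j)}T^{(j)})$. The $T$th coefficient of a series $f$ is $a_T(f)$. We write $|T|=\tr_{F/\Q}\tr T$, and $T\gg0$ means that $T$ is totally positive definite. Elements of $\R^m$ are row vectors.

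\section{Special cycles}

\subsection{Symmetric spaces}

Let $V_\R$ be the completion of $V$ at $\infty_1$, write $(x,x)=2Q(x)$, and let $\HH$ be one sheet of $\{z\in V_\R:Q(z)=-1\}$. We assume that $\Gamma\subset\SO(V)(F)$ preserves $\HH$, and we put $M=\Gamma\backslash\HH$. Note that $V$ is anisotropic.

Let $G_F\subset\SO(V)(F)$ and $G_f\subset\SO(V)(\Af)$ be the kernels of the spinor norm. Then $G_F$ preserves $\HH$, and it is dense in $G_f$ by strong approximation. For a compact open subgroup $K\subset G_f$ put $\Gamma_K=K\cap G_F$. A congruence subgroup is an arithmetic group containing some $\Gamma_K$.

We will use the following fact from \cite{MR}:
\begin{equation}\label{eq:near}
\text{an element of $\SO(V)(F)$ which is close enough to $1$ in $\SO(V)(\Af)$ lies in $G_F$.}
\end{equation}
Indeed, its spinor norm has even valuation outside a fixed finite set, so it lies in a fixed finite group of square classes. It is also a square at any prescribed finite set of primes.

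\subsection{Weighted cycles}

For $X\in V_\R^m$ put $Q(X)=\frac12((X_i,X_j))$ and $u_X(z)=((X_1,z),\ldots,(X_m,z))$. If the $X_i$ are linearly independent, the zero set $c_X\subset\HH$ of $u_X$ is non-empty exactly when $Q(X)>0$. It is then totally geodesic of codimension $m$, and $u_X$ coorients it. For $X\in V^m$ its quotient by the stabilizer of $X$ is a cycle $c(X)$ in $M$. For $T\gg0$ put
\[
c(T,\Phi)=\sum_{X\in\Gamma\backslash V^m,\ Q(X)=T}\Phi(X)\,c(X),
\]
and put $c(T,\Phi)=0$ for all other $T$. We extend this definition linearly to complex-valued $\Phi$.

\begin{lemma}\label{lem:conn}
Suppose that $\Gamma=\Gamma_K$ and $2m<n$. Every closed oriented immersed totally geodesic submanifold of codimension $m$ is, as a current, a rational multiple of some $c(T,\Phi)$.
\end{lemma}

\begin{proof}
The submanifold is covered by $\HH\cap W$ for a subspace $W\subset V_\R$ with $\dim W>k$ and $\dim W\geq3$. By Borel density, the stabilizer of $W$ in $\Gamma$ acts absolutely irreducibly on $W$. There is no room for a second irreducible subspace of this dimension, so $W$ is Galois stable and hence defined over $F$. Our cycle is therefore a rational multiple of some $c(X)$.

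Put $T=Q(X)$. The orbit $KX$ is compact and open in the adelic variety $Q=T$, so its indicator function extends to a $K$-invariant $\Phi$. It remains to see that every rational $X'=\kappa X$, with $\kappa\in K$, lies in $\Gamma X$. By Witt's theorem $X'=gX$ with $g\in\SO(V)(F)$. The groups $\SO(X^\perp)(F)$ and $\SO(V)(F)$ have the same spinor norms \cite[101:8]{OM}, so we may take $g\in G_F$. Then $g^{-1}\kappa\in\SO(X^\perp)(\Af)$ has trivial spinor norm. By strong approximation there is $\delta\in G_F$ fixing $X$ with $g\delta\in K$.
\end{proof}

\begin{theorem}[Bergeron--Millson--Moeglin]\label{thm:BMM}
If $\Gamma=\Gamma_K$ and $j<n/3$, then $H^j(M,\Q)$ is spanned by the classes $c(T,\Phi)$ with $T\in\Sym_j(F)$.
\end{theorem}

The statement in \cite[Theorem 1.5]{BMM} is that totally geodesic submanifolds span, for the congruence subgroups defined by compact open subgroups of $\SO(V)(\Af)$. By \eqref{eq:near}, $\Gamma_K$ contains such a group. The form above follows by pushing forward and applying Lemma \ref{lem:conn}.

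\subsection{Differential characters}

We regard chains as currents, and write $\pa\alpha C$ for the value of a current $C$ on a form $\alpha$. A cooriented chain $Z$ also defines a form $\delta_Z$ with distribution coefficients. The pairing extends to such forms when the singular supports are disjoint. Let $H$ denote harmonic projection, and put $\delta_T=\delta_{c(T,\Phi)}$.

A differential character with curvature $\alpha\in\Omega^m(M)$ is a homomorphism from smooth integral $(m-1)$-cycles to $\R/\Z$ which sends $\partial s$ to $\int_s\alpha$. For a cycle $Z$ of codimension $m$, let $a_Z$ be the coexact solution of $da_Z=H\delta_Z-\delta_Z$. The character $\cl(Z)$ has curvature $H\delta_Z$, and its value on a cycle $c$ disjoint from $Z$ is $\int_ca_Z$ \cite{HLZ}.

We call an integral $(m-1)$-cycle $c$ \emph{generic} if it consists of geodesic simplices whose lifts avoid $c_X$ for every linearly independent $X\in V^m$. Every homology class contains a generic cycle. To find one, straighten a simplicial cycle and move its vertices: a simplex with vertices $z_i$ avoids $c_X$ as soon as $\det(u_X(z_i))\ne0$, and there are countably many $X$.

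The Hodge decomposition of the current $c$ has the form
\[
c=\eta_c+\partial g_c .
\]
Here $\eta_c$ is harmonic, while $g_c$ annihilates harmonic forms and is smooth away from $c$. Since $\pa{a_Z}{\eta_c}=0$, we have
\begin{equation}\label{eq:value}
\cl(Z)(c)=\pa{da_Z}{g_c}=-\pa{\delta_Z}{g_c}\mod\Z .
\end{equation}
Suppose now that $\delta_Z=d\delta_s$ for a rational chain $s$. Then $a_Z+\delta_s$ is closed, with harmonic part $H\delta_s$. Taking $s$ transverse to $c$ we get
\begin{equation}\label{eq:AJ}
\pa{\delta_Z}{g_c}\equiv-\pa{H\delta_s}{c}\mod\Q .
\end{equation}
For generic $c$ we define
\[
b_T(c,\Phi)=\pa{\delta_T}{g_c},\qquad B(c,\Phi)=\sum_{T\gg0}b_T(c,\Phi)\,q^T .
\]

\section{Modular forms}

\subsection{Rational structures}

Let $\MM_w$ be the space of holomorphic Hilbert--Siegel modular forms of genus $m$ and parallel weight $w$, of all congruence levels. Since $F\neq\Q$, Koecher's principle shows that their expansions are supported on the totally positive semidefinite matrices in a lattice. Formal series with such support form an integral domain.

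The action $\gamma\cdot f=f|_w\gamma^{-1}$ of $\Sp_m(F)$ extends to a smooth action of $\Sp_m(\Af)$. This group also acts on Schwartz functions by the Weil representation $\omega$. We use two standard facts \cite{Sh1}, \cite[\S\S9--10]{Sh2}.
\begin{enumerate}[label=(M\arabic*)]
\item $\MM_w$ is spanned by forms with integer Fourier coefficients. So it is stable under any $\Q$-linear map $\lambda:\C\to\C$ applied to the coefficients, and rational forms have bounded denominators.
\item For $\sigma\in\Aut(\C)$ we have $\sigma(g\cdot f)=g^\sigma\cdot\sigma(f)$. Here $g^\sigma$ is the conjugate of $g$ by $\operatorname{diag}(t1_m,1_m)$, and $t\in\widehat\Z^\times$ is the cyclotomic character of $\sigma$.
\end{enumerate}
The Weil representation also satisfies $\sigma(\omega(g)\Phi)=\omega(g^\sigma)\sigma(\Phi)$, because $\sigma$ scales the additive character by $t$. Consequently, if $P$ is an equivariant map from Schwartz functions to modular forms, so is $P^\sigma=\sigma\circ P\circ\sigma^{-1}$.

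\subsection{Arthur parameters}

\begin{lemma}\label{lem:arthur}
Let $\pi$ be a cuspidal automorphic representation of $\Sp_m$ over $F$. Suppose that each archimedean component has the infinitesimal character of a finite-dimensional representation, and that one of them is a discrete series. Then
\begin{enumerate}[label=(\alph*),font=\upshape]
\item at an unramified prime of norm $p$, the Satake eigenvalues of $\pi$ have absolute value at most $p^{m/2-\epsilon}$, where $\epsilon>0$ depends only on $m$;
\item no archimedean component has relative Lie algebra cohomology of bidegree $(d-1,0)$, where $d=m(m+1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 1.5.2]{Ar}, $\pi$ lies in the packet of a parameter $\boxplus_i\,\pi_i[b_i]$. Here $\pi_i$ is unitary cuspidal on $\mathrm{GL}_{n_i}$, and $\sum n_ib_i=2m+1$. At each real place the parameter is of Adams--Johnson type. Thus it has exactly one irreducible summand of odd dimension, of the form $\chi\otimes[2a+1]$ with $\chi$ a character. Hence exactly one $n_i$ is odd, say $n_0$, and $2a+1=b_0$ at every real place.

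By \cite[Th\'eor\`eme 1.1]{AMR}, the local packet is the Adams--Johnson packet. It consists of modules $A_{\mathfrak q}(\lambda)$ with Levi subgroup $\prod_j\mathrm U(p_j,q_j)\times\Sp_a(\R)$. Such a module is a discrete series only if $a=0$. So $b_0=1$, and $b_i\leq m$ for all $i$. The Satake eigenvalues of $\pi_i$ are bounded by $p^{1/2-1/(n_i^2+1)}$ \cite{LRS}, which gives (a).

The cohomology of $A_{\mathfrak q}$ lies in the bidegrees $(R^++j,R^-+j)$ with $j\geq0$, where $R^\pm=\dim(\mathfrak u\cap\mathfrak p^\pm)$ \cite{VZ}. If $R^-=0$, the element of the compact Cartan subalgebra which defines $\mathfrak q$ has non-negative coordinates, and then $R^+=d-a(a+1)/2$. For $a=0$ this is not $d-1$, which gives (b).
\end{proof}

\subsection{Auxiliary theta series}\label{ss:aux}

The following is a variant of the cusp forms of Howe and Piatetski-Shapiro \cite{HPS}. Let $U_0=F^{2m}$ with the sum of squares, and let $U=U_0\oplus U_0$. The group $O=\OO(U_0)$ acts diagonally on $U$, with trivial determinant and trivial spinor norm. Fix two odd primes $\mathfrak p_1\neq\mathfrak p_2$. The character $\varepsilon(h)=\det(h_{\mathfrak p_1})\det(h_{\mathfrak p_2})\in\{\pm1\}$ of $O(\Af)$ is trivial on $O(F)$. Give $[O]=O(F)\backslash O(\Af)$ mass one. For $\Phi_U\in\mathscr S(U(\Af)^j)$ put
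\[
f(\Phi_U)=\int_{[O]}\varepsilon(h)\sum_{y\in U^j}\Phi_U(h^{-1}y)\,q^{Q(y)}\,dh .
\]
This is a finite rational combination of theta series of genus $j$ and weight $2m$. The map $f$ is equivariant, and $f^\sigma=f$.

\begin{lemma}\label{lem:aux}
With notation as above:
\begin{enumerate}[label=(\alph*),font=\upshape]
\item if $j<m$, then $f=0$;
\item if $j=m$, there is a rational $\Phi_U$ with $f(\Phi_U)=q^{T_0}+\sum_{|T|>|T_0|}a_Tq^T$ and $a_T\in\Z$;
\item if $j=m$, the forms $f(\Phi_U)$ with $\Phi_U$ rational have no common zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(a): An element $y\in U^j$ consists of $2j<2m$ vectors of $U_0$. Its stabilizer $O_y$ therefore contains a reflection. After unfolding, the contribution of its orbit has the factor $\int_{[O_y]}\varepsilon=0$.

(b): Let $y_0\in U^m=U_0^{2m}$ be the standard basis of $U_0$, and let $\ell$ be a large integer divisible by $\mathfrak p_1\mathfrak p_2$. Let $\Phi_U$ be the indicator function of the integral tuples congruent to $y_0$ modulo $\ell$. The principal congruence subgroup $K(\ell)\subset O(\Af)$ fixes $\Phi_U$, lies in $\ker\varepsilon$, and acts freely on $[O]$. So all coefficients lie in $\vol(K(\ell))\Z$.

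If $y$ contributes, its $2m\times2m$ Gram matrix is totally positive semidefinite and congruent to that of $y_0$ modulo $\ell$. If the two matrices differ, then $|Q(y)|>|Q(y_0)|$ because $\ell$ is large. If they agree, then $y\in O(F)y_0$, and this orbit contributes $\vol(K(\ell))q^{Q(y_0)}$. Now divide $\Phi_U$ by $\vol(K(\ell))$.

(c): The common zero set is closed and $\Sp_m(F)$-invariant, and it is proper by (b). Every orbit of $\Sp_m(F)$ is dense.
\end{proof}

\section{Special forms}\label{sec:forms}

\subsection{Transgression}

For $v>0$ and $A\in\Sym_m(\R)$ define forms on $\R^m$ by
\[
\varphi_v=(\det v)^{1/2}e^{-\pi uv\,{}^tu}\,du_1\wedge\cdots\wedge du_m,\qquad\psi_{v,A}=\iota_{Y_A}\varphi_v,
\]
where $Y_A$ is the vector field $u\mapsto\frac12uAv^{-1}$. Let $D_A$ denote the derivative with respect to $v$ in the direction $A$. Then $D_A\varphi_v$ is the Lie derivative of $\varphi_v$ along $Y_A$, so $D_A\varphi_v=d\psi_{v,A}$. We obtain forms on $M$,
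\[
\Theta_T(v)=\sum_{Q(X)=T}\Phi(X)\,u_X^*\varphi_v,\qquad\Psi_T(v;A)=\sum_{Q(X)=T}\Phi(X)\,u_X^*\psi_{v,A},
\]
and theta series
\[
\Theta(\Phi)=\sum_T\Theta_T(v)\,q^T,\qquad\Psi(\Phi)=\frac i2\sum_T\Psi_T(v;d\bar\tau^{(1)})\,q^T .
\]
Thus $\Psi$ is a $(0,1)$-form on $\mathfrak H_m^r$ with values in $\Omega^{m-1}(M)$, and $\db\Theta=d\Psi$. These series go back to \cite{KM}. The transgression form of \cite{Ch} is $\Psi_T(v;v)$.

\begin{lemma}\label{lem:forms}
With notation as above:
\begin{enumerate}[label=(\alph*),font=\upshape]
\item $\Theta$ and $\Psi$ have uniform moderate growth, and for $\gamma\in\Sp_m(F)$ we have $\Theta(\omega(\gamma)\Phi)=\Theta(\Phi)|_k\gamma^{-1}$ and $\Psi(\omega(\gamma)\Phi)=\Psi(\Phi)|_k\gamma^{-1}$;
\item $\db^*\Psi$ is a constant multiple of $d^*\Theta$;
\item the Fourier coefficients of $\db\Psi$, and the forms $\Psi_T$ with $\det T=0$, are exact on $M$;
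\item as $t\to\infty$, the forms $\Theta_T(tv)$ tend weakly to $\delta_T$. Consider a compact set which misses $c_X$ for all independent $X$ occurring in the sum. There $\Theta_T(tv)$ and its derivatives decay exponentially, and so does $\Psi_T(tv;A)$ if $\det T\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a), (b): If $v=a\,{}^ta$ with $\det a>0$, then $\varphi_v$ and $\psi_{v,A}$ are the pullbacks of $\varphi_1$ and $\psi_{1,a^{-1}A\,{}^ta^{-1}}$ under $u\mapsto ua$. So $\Theta$ and $\Psi$ are the theta series of the Schwartz forms $e^{-2\pi\tr Q(X)}u_X^*\varphi_1$ and $e^{-2\pi\tr Q(X)}u_X^*\psi_{1,A}$ at $\infty_1$, with Gaussians at the other real places.

Fix a point of $\HH$ and an orthonormal coframe $e^1,\ldots,e^n$ there. The Fock model consists of polynomials in variables $z_{\alpha i}$ and $w_i$, with $\alpha\leq n$ and $i\leq m$. Up to the twist $\det^{(n-1)/2}$, the group $\mathrm U(m)$ acts on each row $(z_{\alpha i})_i$ by the standard representation, and on $(w_i)$ by its dual. Put $\zeta_i=\sum_\alpha z_{\alpha i}e^\alpha$. Our Schwartz forms are the standard Gaussian times polynomials of degree at most one in each coordinate. So, up to non-zero constants, they become
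\[
\varphi=\zeta_1\wedge\cdots\wedge\zeta_m\quad\text{and}\quad\sum_{i,j}A_{ij}w_i\varphi^{(j)},\qquad\varphi^{(j)}=(-1)^{j-1}\zeta_1\wedge\cdots\widehat{\zeta_j}\cdots\wedge\zeta_m .
\]
Their $\mathrm U(m)$-types are $\det^k$ and $\det^k\otimes(\Sym^2)^\vee$. These are the types of a function and of a $(0,1)$-form of weight $k$, so (a) follows from the automorphy of theta series.

The direction $\alpha$ in $\mathfrak{so}(n,1)$ acts by a combination of $\sum_iz_{\alpha i}w_i$ and $\sum_i\partial_{z_{\alpha i}}\partial_{w_i}$. The raising operator with index $ij$ in $\mathfrak{sp}_m$ acts by a combination of $\sum_\alpha z_{\alpha i}z_{\alpha j}$ and $\partial_{w_i}\partial_{w_j}$. All coefficients are non-zero. The derivative terms kill the respective polynomials, and $\iota_\alpha\varphi=\sum_jz_{\alpha j}\varphi^{(j)}$. Hence $d^*\Theta$ and $\db^*\Psi$ both come from non-zero multiples of $\sum_{\alpha,i,j}z_{\alpha i}z_{\alpha j}w_i\varphi^{(j)}$.

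(c): Consider the complex of forms on a Euclidean space whose coefficients are polynomials times a fixed Gaussian. Its only cohomology is in the top degree, and integration detects it. The closed form $D_{A'}\psi_{v,A}-D_A\psi_{v,A'}$ therefore has a primitive in this complex. Pull the primitive back by $u_X$ and sum over $X$.

Now let $\det T=0$. As $V$ is anisotropic, $\ker T$ is the space of linear relations among the $X_i$. So every $u_X$ takes values in the row space $L$ of $T$. The restriction of $\psi_{v,A}$ to $L$ is either zero or a form of top degree with odd coefficient. It has a primitive in the same complex on $L$, and we conclude as before.

(d): Comparison with the majorant of $Q$ gives an estimate
\begin{equation}\label{eq:est}
u_X(z)\,v\,{}^tu_X(z)\geq\epsilon\|X\|^2-C\qquad(Q(X)=T),
\end{equation}
uniformly for $z$ in a compact set. Here $\|\cdot\|$ is a norm on $V^m\otimes_\Q\R$. The $X$ with $\Phi(X)\neq0$ lie in a lattice. So, apart from finitely many terms, the sums and their derivatives are $O(e^{-t})$. For dependent $X$ we have $u_X^*\varphi_{tv}=0$. For independent $X$ the map $u_X$ is a submersion along its zero set, and $\varphi_{tv}$ tends to the delta form at $0$.
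\end{proof}

In particular $\Theta_T(v)$ represents the class of $c(T,\Phi)$. We recover the theorem of \cite{KM} that $H\Theta(\Phi)=\sum_TH\delta_T\,q^T$ is a holomorphic modular form. It is cuspidal by (a).

\subsection{The obstruction}

For a real $(m-1)$-cycle $c$ we define
\[
\Lambda(c,\Phi)=\pa{\Psi(\Phi)}{\eta_c}.
\]
This is a $(0,1)$-form of weight $k$, and it depends only on the homology class of $c$.

\begin{proposition}\label{prp:obs}
The form $\Lambda=\Lambda(c,\Phi)$ is rapidly decreasing, and $\db\Lambda=\db^*\Lambda=0$. If $2m<n$, then $\Lambda=0$.
\end{proposition}

\begin{proof}
The current $\eta_c$ annihilates exact and coexact forms. So Lemma \ref{lem:forms} gives the two equations, and it shows that only non-singular $T$ occur in the expansions of $\Lambda$ and of its $\Sp_m(F)$-translates. Thus $\Lambda$ is cuspidal of uniform moderate growth, and hence rapidly decreasing.

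Suppose that $2m<n$, that is, $k\geq m+1$. At a neat level the Hilbert--Siegel modular variety is a complete K\"ahler manifold. Its canonical bundle has weight $m+1$, and the bundle of weight one is positive. If $k>m+1$, the Bochner--Kodaira inequality shows that the square-integrable harmonic form $\Lambda$ vanishes.

Let $k=m+1$ and $d=m(m+1)/2$. Then $\Lambda$ is a square-integrable harmonic form of type $(rd,1)$. So $*\Lambda$ is a square-integrable harmonic form of type $(rd-1,0)$, and it is therefore holomorphic. It is cuspidal, and it has degree $d-1$ in $\tau^{(1)}$ and degree $d$ in each other variable. Any irreducible constituent of the representation it generates has cohomology of bidegree $(d-1,0)$ at $\infty_1$, and is a holomorphic discrete series at $\infty_2,\ldots,\infty_r$. By Lemma \ref{lem:arthur}(b) there is no such representation.
\end{proof}

\subsection{Non-vanishing}

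\begin{proposition}\label{prp:nonv}
Suppose that $2m>n$. There is a $\Z$-valued $\Phi$ such that, for every $\Gamma$ fixing $\Phi$, we have $\Lambda(c,\Phi)\neq0$ for some special cycle $c$ of dimension $m-1$.
\end{proposition}

\begin{proof}
Fix $X^0\in V^m$ whose span has signature $(m-1,1)$, and put $T=Q(X^0)$. In this proof $X$ always denotes a rational tuple with $Q(X)=T$. Let $\HH_X=\HH\cap\Span_\R X$. Every $z\in\HH$ is uniquely of the form $\sqrt{1+Q(y)}\,\pi(z)+y$, with $\pi(z)\in\HH_X$ and $y\perp X$. The form $\psi_{1,1}$ is a positive function times the angular form of $\R^m$. Hence there is one orientation of $\HH_X$ for which
\begin{equation}\label{eq:pos}
u_X^*\psi_{1,1}=p\cdot\pi^*\vol,\qquad p>0 .
\end{equation}
This orientation depends only on $\xi(X)=X_1\wedge\cdots\wedge X_m$, and it is compatible with isometries of $\HH$.

\emph{Step 1.} We find $Y\in V^{m-1}$ with $Q(Y)\gg0$, and a compact open neighbourhood $\Omega$ of $X^0$ in $V(\Af)^m$, with the following property: $\HH_{X^0}$ meets $c_Y$, and all intersections of $c_Y$ with the $\HH_X$, $X\in\Omega$, are transverse and have the same sign. The method is that of Millson and Raghunathan \cite{MR}.

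Write $Y=y^+(X)+y^-(X)$ for the decomposition along $\Span X\oplus X^\perp$. Put $j=\dim X^\perp=n+1-m$, so that $j\leq m$. Choose $Y$ so that $y^+(X^0)$ spans a totally positive hyperplane of $\Span X^0$ and $y^-(X^0)$ has rank $\min(j,m-1)$. Then $\HH_{X^0}$ meets $c_Y$ transversally in one point.

The tuples $y^\pm(X)$ are polynomial in $X$. If $\HH_X$ meets $c_Y$ at $z$, then $y^+(X)\perp z$. Therefore $0\leq Q(y^+(X))\leq Q(Y)$ at every real place. As $F$ is discrete in its adeles, this forces $Q(y^\pm(X))=Q(y^\pm(X^0))$ once $\Omega$ is small.

Adjoin to the vectors $y_i^\pm(X)$ the contraction of $\xi(X)$ with $\bigwedge_iy_i^+(X)$. If $j=m$, adjoin also the contraction of $*\xi(X)$ with $\bigwedge_iy_i^-(X)$. The resulting family is polynomial in $X$, it spans $V$, and it has the same Gram matrix as the family of $X^0$. So there is $g\in\OO(V)(F)$ taking the family of $X^0$ to that of $X$. It satisfies $gY=Y$ and $g\xi(X^0)=\xi(X)$. If $\Omega$ is small, then $g$ is close to $1$, so it preserves $\HH$ by \eqref{eq:near}. It then carries the oriented $\HH_{X^0}$ to $\HH_X$ and preserves the cooriented $c_Y$. This completes Step 1.

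\emph{Step 2.} Let $\Phi$ be the indicator function of $\Omega$. Let $X^1,\ldots,X^l$ represent the finitely many $\Gamma$-orbits of tuples $X\in\Omega$. Their stabilizers are finite, and hence trivial. Let $c_i$ be the quotient of $\HH_{X^i}$ by the subgroup of $\Gamma$ which fixes $(X^i)^\perp$ pointwise. It is a special cycle. Put $c=\sum_ic_i/\vol(c_i)$. By Step 1, $c$ has non-zero intersection number with $c(Y)$. So $\eta_c$ is the $L^2$ inner product with a non-zero harmonic form $\alpha$, and $\int_c\alpha=\|\alpha\|^2>0$.

Let $a$ lie in the identity component of $\SO(T)(\R)$, and put $v=a\,{}^ta$. Then $X^ia=g_iX^i$, with $g_i$ in the identity component $G_i$ of $\SO(\Span_\R X^i)$. Unfolding gives
\[
\pa{\Psi_T(v;v)}{\eta_c}=\sum_i\int_\HH(u_{X^i}^*\psi_{1,1},\,g_i^*\alpha).
\]
All terms are left invariant, as functions of $a$, under a common cocompact arithmetic subgroup of $\SO(T)$. Averaging over $a$ replaces $g_i^*\alpha$ by a closed $G_i$-invariant form. On each slice $y=\mathrm{const}$ this form is a multiple of $\pi^*\vol$. By Stokes' theorem the multiple is $\vol(c_i)^{-1}\int_{c_i}\alpha$ on every slice. The slices are orthogonal to the fibres of $\pi$. So by \eqref{eq:pos} the average equals
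\[
\Big(\int_\HH p\,|\pi^*\vol|^2\Big)\int_c\alpha>0 .
\]
Thus $\Lambda(c,\Phi)\neq0$, and $\Lambda(c_i,\Phi)\ne0$ for some $i$.
\end{proof}

\section{Linking numbers}

This section is devoted to the following rationality statement.

\begin{proposition}\label{prp:rat}
Let $c$ be generic, let $\Phi$ be $\Z$-valued, and suppose that $\Lambda(c,\Phi)=0$. Put $B=B(c,\Phi)$. Then $B-\lambda(B)\in\MM_k$ for every $\Q$-linear map $\lambda:\C\to\C$ with $\lambda(1)=1$. If $\lambda$ takes values in $\Q$, then $\lambda(B)$ has bounded denominators.
\end{proposition}

\subsection{Improper intersections}

As in \cite{Ch}, we define the linking number of $\partial s$ with $c(T,\Phi)$ by
\[
\iota_T(s,\Phi)=\lim_{t\to\infty}\int_s\Theta_T(tv).
\]
We need it in cases where the two cycles meet.

\begin{lemma}\label{lem:half}
Let $s$ be a smooth integral $m$-chain with $\partial s=\sum_ic_i$. Suppose that $c_i$ is the image of an integral cycle in $\Gamma_i\backslash(\HH\cap W_i)$, where $W_i\subset V_\R$ is a subspace stable under a subgroup $\Gamma_i\subset\Gamma$. Suppose also that, whenever $X\in V^m$ and $u_X(W_i)=\R^m$, the map $u_X$ has no zero on the preimage of this cycle in $\HH\cap W_i$. Then, for $\Z$-valued $\Phi$, the limit $\iota_T(s,\Phi)$ exists, is independent of $v$, and lies in $\frac12\Z$.
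\end{lemma}

\begin{proof}
Lift the simplices of $s$ to obtain a finite chain $\tilde s$ in $\HH$. Lift $c_i$ to $\tilde c_i$ in $\HH\cap W_i$ in the same way. By \eqref{eq:est}, the current
\[
D=\sum_{Q(X)=T}\Phi(X)\,(u_X)_*\tilde s
\]
is a finite sum on the unit ball of $\R^m$. It is given there by an integrable $\Z$-valued function, and $\int_s\Theta_T(tv)=\int_{|u|<1}D\varphi_{tv}+o(1)$. By $\Gamma$-invariance,
\[
\partial D=\sum_i\sum_{Q(X)=T}\Phi(X)\,(u_X)_*\tilde c_i .
\]
Group the terms according to $i$ and the subspace $L=u_X(W_i)$. Each group is a sum over a $\Gamma_i$-stable set of $X$, so it is a closed current. If $L=\R^m$ it vanishes near $0$, by hypothesis. If $\dim L<m-1$ it is zero. If $L$ is a hyperplane, it is a closed current of top dimension in $L$, and hence a constant multiple of $L$.

It follows that near $0$ we have $D=d_0+\sum_Ld_L\sgn\ell_L$, with constants $d_0,d_L$ and linear forms $\ell_L$. The Gaussian is even, so the limit is $d_0$. Finally, $2d_0=D(u)+D(-u)\in\Z$.
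\end{proof}

\begin{remark}
If $\dim W_i=m$, the last hypothesis holds automatically. So the linking numbers of \cite{Ch}, which are shown there to be rational, are half-integers. This was suggested in loc.\ cit.
\end{remark}

\subsection{A null-homologous cycle}

Let $V'=V\oplus U$, with $U$ as in Section \ref{ss:aux}. Objects attached to $V'$ carry a prime. Let $K\subset G'_f$ be a compact open subgroup with $\Gamma'_K$ torsion-free. Put $M'=\Gamma'_K\backslash\HH'$ and $\Gamma_1=\Gamma\cap\Gamma'_K$.

The group $O(\Af)$ lies in $G'_f$. So for $h\in O(\Af)$ there is $\gamma_h\in G'_F$ with $\gamma_hh\in K$. As $h$ commutes with $\Gamma_1$, we obtain a map
\[
i_h:\Gamma_1\backslash\HH\to M',\qquad z\mapsto\gamma_hz .
\]
It is independent of the choice of $\gamma_h$, and it is a locally constant function of $h\in[O]$. For a current $C$ on $M$, with preimage $C_1$ on $\Gamma_1\backslash\HH$, put
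\[
J(C)=\frac1{[\Gamma:\Gamma_1]}\int_{[O]}\varepsilon(h)\,(i_h)_*C_1\,dh .
\]
This is a finite rational combination of pushforwards, so $J$ commutes with $\partial$.

If $\Phi'$ is $K$-invariant, then $\Phi'(\gamma_hX')=\Phi'(h^{-1}X')$. On $\HH$ we have $u_{(X,y)}=u_X$. Hence, for $K$-invariant $\Phi\otimes\Phi_U$ and in any genus,
\begin{equation}\label{eq:seesaw}
\pa{\Theta'(\Phi\otimes\Phi_U)}{J(C)}=f(\Phi_U)\,\pa{\Theta(\Phi)}{C},
\end{equation}
and the same holds for $\Psi$.

\begin{lemma}\label{lem:kill}
For every integral $(m-1)$-cycle $c$ in $M$, the cycle $J(c)$ bounds a rational chain in $M'$.
\end{lemma}

\begin{proof}
A $K$-invariant $\Phi'\in\mathscr S(V'(\Af)^{m-1})$ is a sum of products $\Phi\otimes\Phi_U$ with $\Phi$ invariant under $\Gamma_1$. The computation which gave \eqref{eq:seesaw}, together with Lemma \ref{lem:aux}(a), shows that $\pa{\Theta'(\Phi')}{J(c)}=0$. So $J(c)$ has intersection number zero with every $c(T,\Phi')$ of codimension $m-1$. Since $m-1<(n+4m)/3$, these classes span $H^{m-1}(M',\Q)$ by Theorem \ref{thm:BMM}.
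\end{proof}

\subsection{Proof of Proposition \ref{prp:rat}}

Let $\Phi_U$ be rational, and choose $K$ fixing $\Phi\otimes\Phi_U$. Write $J(c)=\partial s$ by Lemma \ref{lem:kill}. For $K$-invariant $\Phi'$ put
\[
P(\Phi')=\pa{\Theta'(\Phi')}{s-J(g_c)},\qquad I(\Phi')=\sum_T\iota_T(s,\Phi')\,q^T .
\]
Lemma \ref{lem:half} applies to an integer multiple of $s$, with the subspaces $\gamma_hV_\R$. Indeed, $u_{(X,y)}$ maps $V_\R$ onto $\R^m$ only if $X$ is linearly independent, and $c$ is generic. So for rational $\Phi'$ the series $I(\Phi')$ is rational, with bounded denominators.

We have $\partial(s-J(g_c))=J(\eta_c)$. By \eqref{eq:seesaw},
\[
\db P(\Phi\otimes\Phi_U)=\pa{\Psi'(\Phi\otimes\Phi_U)}{J(\eta_c)}=f(\Phi_U)\,\Lambda(c,\Phi)=0 .
\]
Thus $P(\Phi\otimes\Phi_U)\in\MM_{k+2m}$. Its $T$th coefficient $\pa{\Theta'_T(tv)}{s-J(g_c)}$ is independent of $t$, and we let $t\to\infty$. By \eqref{eq:est} for $V'$, only finitely many $y\in U^m$ affect the limit of the second term. For each of them $\pa{\Theta_{T-Q(y)}(tv)}{g_c}$ tends to $b_{T-Q(y)}(c,\Phi)$. This follows from Lemma \ref{lem:forms}(d), as $g_c$ is smooth away from $c$. We obtain an identity of formal series
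\begin{equation}\label{eq:key}
P(\Phi\otimes\Phi_U)=I(\Phi\otimes\Phi_U)-f(\Phi_U)\,B(c,\Phi).
\end{equation}

Abbreviate it to $P=I-fB$, and put $R=B-\lambda(B)$. The series $I$ and $f$ are rational, so $fR=\lambda(P)-P$. This lies in $\MM_{k+2m}$ by (M1). As $\Phi_U$ varies, the meromorphic modular forms $(fR)/f$ all coincide, since $(f_1R)f_2=(f_2R)f_1$. By Lemma \ref{lem:aux}(c) their common value is holomorphic. Its expansion is $R$, because the formal series form an integral domain. So $R\in\MM_k$.

Suppose that $\lambda$ takes values in $\Q$. Then $f\lambda(B)=I-\lambda(P)$ has bounded denominators by (M1). Take $f$ as in Lemma \ref{lem:aux}(b). Induction on $|T|$ shows that the same denominator serves for $\lambda(B)$. \qed

\subsection{Equivariance}

For $\sigma\in\Aut(\C)$ and complex-valued $\Phi$ put
\[
R_\sigma(c,\Phi)=B(c,\Phi)-\sigma\big(B(c,\sigma^{-1}\Phi)\big).
\]
This is $\C$-linear in $\Phi$.

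\begin{lemma}\label{lem:equiv}
Suppose that $2m<n$ and that $c$ is generic. Then $\Phi\mapsto R_\sigma(c,\Phi)$ is an $\Sp_m(\Af)$-equivariant map from $\Gamma$-invariant Schwartz functions to cusp forms in $\MM_k$.
\end{lemma}

\begin{proof}
The values lie in $\MM_k$ by Propositions \ref{prp:obs} and \ref{prp:rat}. Formula \eqref{eq:key} now holds for every $K$-invariant product $\Phi\otimes\Phi_U$ with $\Phi$ invariant under $\Gamma$. Since $I^\sigma=I$ and $f^\sigma=f$, it gives
\[
f(\Phi_U)\,R_\sigma(c,\Phi)=(P^\sigma-P)(\Phi\otimes\Phi_U).
\]
The maps $f$ and $P$ are equivariant, and so is $P^\sigma$ by (M2). Hence $R_\sigma$ is equivariant. Every translate of $R_\sigma(c,\Phi)$ is therefore supported on $T\gg0$, so it is a cusp form.
\end{proof}

\section{Modularity}

\subsection{Proof of Theorem \ref{thm:A}}

Choose generic cycles $c_1,\ldots,c_l$ generating $H_{m-1}(M,\Z)$. By Propositions \ref{prp:obs} and \ref{prp:rat}, there are $R_i\in\MM_k$ and $N\geq1$ such that each $N(B(c_i,\Phi)-R_i)$ has integer coefficients. By (M1), the $R_i$ and the components of $H\Theta(\Phi)$ lie in a finite-dimensional subspace of $\MM_k$ spanned by forms with integer coefficients. Let $f_1,\ldots,f_e$ be a $\Z$-basis of all the forms with integer coefficients in this subspace. This lattice is saturated in the group of integral series. So the vectors $\mathbf a_T=(a_T(f_1),\ldots,a_T(f_e))$ generate $\Z^e$.

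Suppose that $\sum_Tr_T\mathbf a_T=0$ is a finite relation with $r_T\in\Z$, and put $Z=\sum_Tr_Tc(T,\Phi)$. Then $H\delta_Z=0$, so $\cl(Z)$ vanishes on boundaries. By \eqref{eq:value}, $N\cl(Z)$ also vanishes on every $c_i$. Hence $N\cl(Z)=0$. So $\mathbf a_T\mapsto N\cl(c(T,\Phi))$ defines a homomorphism $\Z^e\to\Pic^m(M)$. We let $x_1,\ldots,x_e$ be the images of the basis vectors. The last assertion of the theorem follows because the $N$-torsion of $\Pic^m(M)$ is finite. \qed

\subsection{Proof of Theorem \ref{thm:B}}

Note that $2m<n$ and $m-1<n/3$. Passing to a finite cover, we may assume that $\Gamma=\Gamma_K$. Then $M=G_F\backslash(\HH\times G_f/K)$. The Hecke algebra of $(G_f,K)$ acts compatibly on chains, forms and Schwartz functions, and it commutes with $H$.

Let $\mathcal Z$ be the space of null-homologous rational combinations of the cycles $c(T,\Phi)$. By Lemma \ref{lem:conn} it contains the boundary of the given chain. Fix $\sigma\in\Aut(\C)$, acting on $H^{m-1}(M,\Q)\otimes\C$ through the second factor. For $Z\in\mathcal Z$ write $\delta_Z=d\delta_s$ with $s$ a rational chain, and put
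\[
A(Z)=[H\delta_s]-\sigma[H\delta_s]\in H^{m-1}(M,\C).
\]
This is independent of $s$. Its $\C$-linear extension to $\mathcal Z\otimes\C$ commutes with Hecke operators. We show that $A=0$. As $\sigma$ is arbitrary, this means that $[H\delta_s]$ is rational, and then $\int_s\eta=\pm\int_MH\delta_s\wedge\eta$ is rational.

By \eqref{eq:AJ}, for $Z=\sum_ic(T_i,\Phi_i)\in\mathcal Z\otimes\C$ and generic $c$ we have
\begin{equation}\label{eq:AR}
\pa{A(Z)}{c}=-\sum_ia_{T_i}\big(R_\sigma(c,\Phi_i)\big).
\end{equation}
Fix such a $Z$. By Theorem \ref{thm:BMM}, the space $H^{m-1}(M,\C)$ is spanned by the Fourier coefficients of finitely many cusp forms $H\Theta(\Phi^\flat_j)$ of genus $m-1$. (If $m=1$ these are constants.) Choose a prime $\mathfrak p$ of large norm $p$ at which $V$ is split and at which $K$, the $\Phi_i$ and the $\Phi_j^\flat$ are unramified.

Let $t$ be the spherical Hecke operator at $\mathfrak p$ whose Satake transform is the square of the trace on $\SO_{2k}(\C)$. This function is invariant under the centre, so $t$ belongs to the Hecke algebra of $G_f$. By the unramified theta correspondence \cite{Ra}, $t$ acts on unramified Schwartz functions of genus $j<k$ as a spherical Hecke operator $t_j$ of $\Sp_j(F_{\mathfrak p})$. The Satake transform of $t_j$, as a function on $\SO_{2j+1}(\C)$, is
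\[
\Big(\tr+\sum_{|i|<k-j}p^i\Big)^2 .
\]

Cusp forms of weight $k$ and genus $j\leq m$ generate discrete series at infinity. Our hypothesis says that $m/2\leq k-m$. So by Lemma \ref{lem:arthur}(a) their Satake parameters have trace $o(p^{k-m})$. It follows that the eigenvalues of $t_m$ on cusp forms are $o(p^{2(k-m)})$. Those of $t_{m-1}$, and hence those of $t$ on $H^{m-1}(M,\C)$, are $(1+o(1))p^{2(k-m)}$. For large $p$ the two sets are disjoint.

Let $\chi$ be the characteristic polynomial of $t_m$ on the cusp forms of some level which is prime to $\mathfrak p$ and fixes all the $\Phi_i$. Then $\chi(t)Z=\sum_ic(T_i,\chi(t_m)\Phi_i)$. By Lemma \ref{lem:equiv},
\[
R_\sigma(c,\chi(t_m)\Phi_i)=\chi(t_m)R_\sigma(c,\Phi_i)=0 .
\]
So \eqref{eq:AR} gives $\chi(t)A(Z)=A(\chi(t)Z)=0$. As $\chi(t)$ is invertible on $H^{m-1}(M,\C)$, we conclude that $A(Z)=0$. \qed

\subsection{Proof of Theorem \ref{thm:C}}

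Parts (a) and (b) follow from the first assertion and Propositions \ref{prp:obs} and \ref{prp:nonv}. To prove that assertion, take $c$ generic in its homology class. By definition \cite{Ch}, the character $\hat c(T,\Phi,v)$ has curvature $\Theta_T(v)$, and its value on $c$ is $-\beta_T(v)$, where
\[
\beta_T(v)=\int_1^\infty\pa{\Psi_T(tv;v)}{c}\,dt .
\]
The formula for the product of sparks \cite{HLZ} gives
\[
\hat c(T,\Phi,v)\star\hat c=\pm\beta_T(v)+\pa{\Theta_T(v)}{C}\mod\Z,
\]
with a sign and a current $C$ that do not depend on $T$ or $v$. The function $\pa{\Theta(\Phi)}C$ is modular. We may therefore replace \eqref{eq:S} by the reduction of $G(\Phi)=\sum_T\beta_T(v)q^T$. Consider the smooth modular form
\[
F_c=\pa{\Theta(\Phi)}{g_c},\qquad\db F_c=\pa{\Psi(\Phi)}{c}-\Lambda(c,\Phi).
\]

Suppose first that $\Lambda(c,\Phi)=0$. Then $\frac d{dt}\pa{\Theta_T(tv)}{g_c}=\pa{\Psi_T(tv;v)}{c}$. Integrating from $1$ to $\infty$ gives $\pa{\Theta_T(v)}{g_c}=b_T(c,\Phi)-\beta_T(v)$. By Proposition \ref{prp:rat} there are $R\in\MM_k$ and $N\geq1$ such that $N(B(c,\Phi)-R)$ is integral. The modular form $N(R-F_c)$ is then congruent to $NG(\Phi)$ modulo $\Z$.

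For the converse we need two properties of $G$. By Lemma \ref{lem:forms}(c), the $1$-form $A\mapsto\pa{\Psi_T(v;A)}{c}$ on the cone $v>0$ is closed, and it vanishes if $\det T=0$. Otherwise it decays exponentially along rays, by Lemma \ref{lem:forms}(d). So it equals $-d\beta_T$. Thus, coefficient by coefficient,
\begin{equation}\label{eq:dG}
\db G(\Phi)=-\pa{\Psi(\Phi)}{c}.
\end{equation}

Next, $G(\Phi)$ converges uniformly and is bounded on every region $\operatorname{Im}\tau^{(j)}\geq\epsilon$, $1\leq j\leq r$. To see this, put $\rho^2=uv\,{}^tu$. Then $\int_1^\infty\psi_{tv,v}\,dt$ is the angular form for the metric $v$, normalized to have mass one, times
\[
\Gamma(\tfrac m2,\pi\rho^2)/\Gamma(\tfrac m2)=O\big((1+\rho)^me^{-\pi\rho^2}\big).
\]
Dependent $X$ do not contribute. For the others, $u_X$ induces a projective linear map from each geodesic simplex of $c$ to the sphere. So the pullback of the angular form has mass at most one on the simplex. Moreover $|q^{Q(X)}|e^{-\pi\rho^2}=e^{-\pi\mu}$, where $\mu\geq\rho^2/2$ is the value at $X$ of the majorant attached to $z$ and $\operatorname{Im}\tau$. The series is thus dominated by a positive definite theta series.

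Now let $E$ be a smooth modular form congruent to $NG(\Phi)$ modulo $\Z$. Its coefficients differ from the $N\beta_T$ by continuous $\Z$-valued functions, that is, by constants. So $\db E=-N\pa{\Psi(\Phi)}c$ by \eqref{eq:dG}. For $\gamma\in\Sp_m(F)$, Lemma \ref{lem:forms}(a) and \eqref{eq:dG} show that
\[
E|_k\gamma^{-1}-NG(\omega(\gamma)\Phi)
\]
is holomorphic. It is invariant under an arithmetic subgroup of the Siegel parabolic, so by Koecher's principle it is bounded on the regions above. Hence $E$ has moderate growth at every cusp, and so does $E+NF_c$.

Finally, $\db(E+NF_c)=-N\Lambda(c,\Phi)$. By Proposition \ref{prp:obs}, $\Lambda=\Lambda(c,\Phi)$ is rapidly decreasing and $\db^*\Lambda=0$. We may therefore integrate by parts:
\[
-N\|\Lambda\|^2=\big(\db(E+NF_c),\Lambda\big)=\big(E+NF_c,\db^*\Lambda\big)=0 .
\]
So $\Lambda=0$. \qed

\begin{remark}
In \cite{Ch} the series are vector-valued of level one, with components indexed by the indicator functions $\Phi_\mu$ of the cosets of a lattice in its dual. Theorem \ref{thm:C}(a) also holds in that form. The coefficients of the $B(c,\Phi_\mu)$ and the number $1$ span a finite-dimensional $\Q$-space, by Proposition \ref{prp:rat}. On this space a projection $\lambda$ to $\Q$ is a complex linear combination $\sum a_\sigma\sigma$ with $\sum a_\sigma=1$. So the forms $R$ used above are the values of $\sum a_\sigma R_\sigma$, which is equivariant by Lemma \ref{lem:equiv}.
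\end{remark}

\end{document}
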